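\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\cJ{\mathcal{J}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\l{\lambda}
\def\db{\overline\partial_b}
\def\d{\partial}
\def\x{\times}
\def\we{\wedge}
\def\sm{\smallsetminus}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{defi}{Definition}[section]
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{rem}[defi]{Remark}

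\title{On the Seifert conjecture for normal almost contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Reeb field of any normal almost contact structure on a
homology sphere has a closed orbit, provided the dimension is not
congruent to $7$ modulo $8$. For structures on the sphere that are
homotopic to the standard one, the same holds in every dimension not
congruent to $47$ modulo $48$. Nothing is assumed about the Levi form,
and the flow need not preserve a metric: we give an example on $S^5$ with
positive entropy. These results come from an integrality theorem, valid
on every closed manifold: if there is no closed orbit, then the
Riemann--Roch numbers of a filling, computed with Bott connections, have
integer real parts. As an application, the complex structures of
Calabi--Eckmann type on products of such spheres contain elliptic curves.
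\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a manifold of dimension $2n+1$, with a vector field $\xi$, a
$1$-form $\eta$ such that $\eta(\xi)=1$, and a complex structure $J$ on
the bundle $H:=\ker\eta$. Setting $J\d_s:=\xi$ extends $J$ to the cylinder
$M\x\R$, and the extension is integrable iff
\be\label{normal}
[H^{0,1},H^{0,1}]\subset H^{0,1}\quad\mbox{and}\quad
[\xi,H^{0,1}]\subset H^{0,1}.
\ee

\begin{defi}[\cite{sh}]
If (\ref{normal}) holds, $(\xi,\eta,J)$ is a {\em normal almost contact
structure}, with {\em Reeb field} $\xi$. We call it {\em aperiodic} if
$\xi$ has no closed orbit.
\end{defi}

These structures underlie the classical non-K\"ahler complex manifolds.
Morimoto \cite{mor} showed that the product of two of them is complex,
with $J\xi_1=\xi_2$, and the round spheres give back the manifolds of Hopf
and of Calabi and Eckmann \cite{ce}. If the Levi form
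$d\eta(\cdot,J\cdot)$ is definite, the structure is {\em Sasakian}.
Belgun proved that the generalized Calabi--Eckmann threefolds of generic
type are, up to a modification, local products of Sasakian manifolds, and
he obtained their global structure from a study of the Reeb orbits
\cite{bel}. The link between the dynamics and the complex geometry is
direct: the product of two closed orbits is an elliptic curve.

A Sasakian Reeb field is Killing, so the closure of its flow is a torus.
This is the source of the known existence results for closed orbits in
higher dimensions, due to Rukimbira \cite{ruk}, see also Ornea and
Verbitsky \cite{ov}. In dimension $3$ one can use classifications instead:
that of Geiges for normal almost contact manifolds \cite{gei}, and that of
Brunella and Ghys for all transversely holomorphic flows \cite{bru},
\cite{ghys}. In general, however, the flow of a normal structure preserves
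no metric, and already on $S^5$ it can have positive entropy (see the
Example in Section \ref{spheres}).

We are thus led to the question of Seifert \cite{sei}, whether a flow on
an odd-dimensional sphere must have a closed orbit. Seifert proved this
for flows close to the Hopf flow on $S^3$. For arbitrary smooth flows the
answer is negative, even in the homotopy class of the Hopf flow, by the
work of Wilson \cite{wil} and K. Kuperberg \cite{kup}. It is positive for
Reeb fields of contact forms in dimension $3$, by Taubes \cite{tau}.

In this paper we show that {\em every normal almost contact structure on a
homology sphere of dimension $m\not\equiv7 \pmod 8$ has a closed orbit}.
The same holds for every normal structure on $S^m$ that is homotopic to
the standard one, {\em unless $m\equiv 47\pmod{48}$} (Theorem
\ref{seifert}). The other cases in dimensions $8k+7$ remain open, see
Remark \ref{open}.

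The reason is a general integrality theorem. A normal almost contact
manifold $M$ bounds a stably complex manifold $W$, and Bott's vanishing
theorem makes the Chern numbers of $W$ well defined. They are complex
numbers, which satisfy no integrality condition in general; the Hopf flow
on $S^3$, for example, has Todd number $5/12$. We prove that {\em if the
flow is aperiodic, then the real parts of the Riemann--Roch numbers of
$W$ are integers}, as if $W$ were closed (Theorem \ref{integ}). If $W$ is
almost complex, of even complex dimension $d$ and with $c_1=0$, it follows
that $d\cdot\chi(W)$ is divisible by $24$. For the ball this forces
$24\mid d$.

The proof combines several classical ideas. We use a distributional
Lefschetz number in the spirit of Atiyah \cite{at} and Guillemin
\cite{gui}. That closed orbits govern an eta invariant goes back to
Millson \cite{mil}, for geodesic flows of hyperbolic manifolds. The
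congruence modulo $24$ is known for closed manifolds, where it is due to
Gritsenko \cite{gri} and comes from an identity of Libgober and Wood
\cite{lw}. Our difficulty is that there is neither an invariant metric nor
any hyperbolicity. The relevant Dirac operator is therefore not
self-adjoint, and the local term in its eta invariant is not given by a
Chern--Weil formula. We determine this term by Gelfand--Fuks cohomology.

The paper is organized as follows. In Section \ref{basics} we recall the
local structure and define the Bott numbers. In Section \ref{spec} we show
that an aperiodic flow has a Dirac operator with symmetric spectrum. In
Section \ref{eta} we deduce the integrality theorem. Finally, in Section
\ref{spheres}, we apply it to spheres and describe the example.

\section{Normal almost contact geometry: basics and the Bott numbers}
\label{basics}

From now on $M$ is a closed, connected, normal almost contact manifold of
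dimension $2n+1\ge3$, and $d:=n+1$ is the complex dimension of
$X:=M\x\R$. All data are smooth.

The field $\d_s-i\xi$ is holomorphic on $X$. By straightening it we obtain
{\em adapted coordinates} $(z_1,\dots,z_n,t)$ on $M$ and a real function
$\f(z)$, such that
$$\xi=\d_t,\qquad H^{0,1}=\mathrm{span}\{\d_{\bar z_j}-i\f_{\bar z_j}\d_t\}.$$
Two such systems are related by $z\mapsto f(z)$,
$t+i\f\mapsto t+i\f+h(z)$, with $f$ and $h$ holomorphic. Conversely, every
function $\f$ defines a normal structure in this way.

The involutive bundle $V:=\C\xi\oplus H^{0,1}$ is the common kernel of the
forms $dz_j$, and $d\eta$ vanishes on $V$. A {\em basic bundle} is a
complex vector bundle with a flat partial connection along $V$. The main
examples are
$$N:=H^{1,0}\simeq (TM\otimes\C)/V,$$
its tensor bundles, and in particular $K:=\Lambda^nN^*$. Note that
$TX|_M=N\oplus\C$. We need two further constructions. If $E$ is basic and
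$\tau\in\R$, adding $i\tau\eta$ to the partial connection gives a basic
bundle $E_\tau$. If $K$ has a nowhere vanishing smooth section, with
connection form $\theta$, then for $\sigma\in\R$ the trivial line bundle
with connection form $\sigma\theta$ is a basic bundle $K^\sigma$.

A {\em metric} will mean a hermitian metric $g$ on $H$, not assumed to be
invariant under the flow. It induces the Riemannian metric $\eta^2+g$ on
$M$, and hermitian metrics on the bundles above.

A {\em Bott connection} on a basic bundle is a connection that extends the
partial one. A hermitian metric determines a Bott connection, by requiring
that it preserve the metric in the directions of $H$. We denote the
unitary part of this connection by $\nabla^u$.

\begin{defi}
A {\em filling} of $M$ is a compact connected oriented manifold $W$ with
boundary $M$, together with a complex vector bundle $T$ of rank $d$ and a
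stable real isomorphism $T\simeq TW$. Along $M$ these data are required to
be those of $TX$, with $\d_s$ pointing outwards. It is an {\em
$SU$-filling} if $\det T$ is trivial.
\end{defi}

Fillings always exist, because complex bordism vanishes in odd dimensions
\cite{stong}, and a stable bundle on $W$ can be reduced to rank $d$
relative to $M$. An almost complex manifold bounded by $M$, whose
structure along $M$ is that of $X$, is a filling with $T=TW$.

Choose a connection on $T$ that, near $M$, is the pull-back of the sum of
a Bott connection on $N$ and the trivial connection on $\C$. For a power
series $P$ in the Chern classes, its {\em Bott number} is
$$\cB(P):=\int_WP(T)\in\C .$$
The {\em conjugate} structure $\overline M$ is $(M,-\xi,-\eta,-J)$. It is
filled by $W$ with the bundle $\overline T$.

\begin{prop}\label{bott}
\begin{enumerate}
\item $\cB(P)$ does not depend on the connection.
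\item $\cB(c_d)$ is an integer, congruent to $\chi(W)$ modulo $2$, and
equal to $\chi(W)$ if $T=TW$.
\item If $P$ has real coefficients, then $\im\cB(P)$ depends only on $M$,
and passing to $\overline M$ conjugates $\cB(P)$.
\end{enumerate}
\end{prop}
\begin{proof}
Two choices differ by the integral over $M$ of a transgression form. This
is a sum of products of $n+1$ factors, each of which is a difference of
Bott connections or the curvature of a Bott connection. All these factors
lie in the ideal generated by $dz_1,\dots,dz_n$, so the products vanish.

The section $\d_s$ is parallel near $M$, so $\cB(c_d)$ is the obstruction
to extending it to a nowhere vanishing section of $T$. For $TW$ this
obstruction is $\chi(W)$. Its reduction modulo $2$ is a relative
Stiefel--Whitney number, which is a stable invariant.

Finally, $2i\im\cB(P)$ is the integral over $M$ of the transgression of
$P$ between a Bott connection and its adjoint. Under conjugation, $c_j$
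becomes $(-1)^j\overline{c_j}$, and the orientation is multiplied by
$(-1)^d$.
\end{proof}

\begin{defi}
The {\em Riemann--Roch numbers} of the filling are
$$\chi^p(\sigma):=\re\cB\big(\Td(T)\ch(\Lambda^pT^*)\,e^{-\sigma c_1(T)}\big),
\qquad 0\le p\le d,\quad\sigma\in\R .$$
We write $\chi^p:=\chi^p(0)$.
\end{defi}

For the Hopf flow on $S^3$, filled by the ball, one finds $\cB(c_1^2)=4$
and $\cB(c_2)=1$, hence $\chi^0=5/12$.

\section{The Dolbeault complex of the flow. Symmetry of the spectrum}
\label{spec}

Let $E$ be a basic bundle with a hermitian metric. Its partial connection
defines the Cauchy--Riemann complex $(\cC,\db)$, where $\cC^q$ is the space
of sections of $\Lambda^q(H^{0,1})^*\otimes E$. It also defines the Lie
derivative $L$ along $\xi$, which commutes with $\db$. The operator
$e^{-rL}$ is the action of the flow at time $-r$.

Set $\cV:=\cC\oplus\eta\we\cC$, graded by the total degree, and let $\e$
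and $\iota$ be the exterior product with $\eta$ and the contraction with
$\xi$. Brackets of operators are graded, and $\Str$ is the supertrace.
Operators on $\cC$ are extended to $\cV$ so that their brackets with $\e$
and $\iota$ vanish. For $\l\in\C$ we put
$$a_\l:=\db+\e(L+\l),\qquad b_\l:=(a_{\bar\l})^*,\qquad D_\l:=a_\l+b_\l .$$
Thus $a_\l$ is the Dolbeault operator of $X$, acting on forms that depend
on $s$ through the factor $e^{i\l s}$. We normalize the norms of forms so
that $\Delta_\l:=D_\l^2=[a_\l,b_\l]$ has the principal symbol of the
Laplacian. All these operators depend holomorphically on $\l$.

Identify $\cV^{ev}=\cC^{ev}\oplus\eta\we\cC^{odd}$ with $\cC$. On this
space
\be\label{R}
(\e+\iota)D_\l=\l+R,\qquad
R=\begin{pmatrix}L&-(\db+\db^*)\\ \db+\db^*&L^*\end{pmatrix},
\ee
and $D_\l(\e+\iota)=\l+R^*$. The sum $R+R^*$ has order zero. Hence
$$A:=-iR$$
is a bounded perturbation of a self-adjoint Dirac operator. It is the
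tangential operator of $\overline\d+\overline\d^*$ on $X$, for the inward
normal $-\d_s$. Its spectrum is discrete and lies in a horizontal strip.
Let $n(\mu)$ be the algebraic multiplicity of $\mu\in\C$ as an eigenvalue
of $A$.

\begin{prop}\label{symm}
\begin{enumerate}
\item The numbers $n(\mu)-n(-\bar\mu)$ do not depend on the metrics.
\item If $M$ is aperiodic, they all vanish.
\item For $\tau$ outside a countable set, which does not depend on the
metrics, the operator $A$ of $E_\tau$ has no eigenvalue on the imaginary
axis.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{R}), $D_\l$ is invertible for large real $\l$. By analytic
Fredholm theory, $\Delta_\l^{-1}$ is then meromorphic on $\C$, and its
principal parts are smoothing operators of finite rank. The same holds for
$$h_\l:=b_\l\Delta_\l^{-1},\qquad\mbox{which satisfies}\quad[a_\l,h_\l]=1 .$$
So the complex $(\cV,a_\l)$ is acyclic for $\l$ outside a discrete set.
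Replacing $E$ by $E_\tau$ replaces $a_\l$ by $a_{\l+i\tau}$. For real
$\l$, the operator $D_\l$ is invertible iff the complex is acyclic. This
proves the third claim.

For the other two, we introduce
$$m(\l_0):=\Str\Res_{\l_0}(\e h_\l).$$
The operator $(\e+\iota)D_\l^{-1}$ equals $(\l+R^*)^{-1}$ on $\cV^{ev}$,
and it is conjugate to $(\l+R)^{-1}$ on $\cV^{odd}$. The supertrace of its
residue at $\l_0$ is therefore the multiplicity of $-\l_0$ for $R^*$,
minus its multiplicity for $R$. On the other hand,
$D_\l^{-1}=h_\l+a_\l\Delta_\l^{-1}$, and the part of
$(\e+\iota)D_\l^{-1}$ that preserves the degree is
$$\e h_\l+\iota a_\l\Delta_\l^{-1}=\e h_\l+(h_{\bar\l}\,\e)^*.$$
Hence this difference of multiplicities equals
$m(\l_0)-\overline{m(\bar\l_0)}$. It is thus enough to show that $m$ does
not depend on the metrics, and that it vanishes if $M$ is aperiodic. We do
this by relating $m$ to a Lefschetz number of the flow.

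Let $\Sigma\subset T^*M\sm0$ be the cone of covectors that vanish on
$\xi$. Call a pseudodifferential operator $P$ {\em negligible} if its
microsupport is disjoint from $\Sigma$. Since $L$ is elliptic outside
$\Sigma$, for every $k$ we can then write $P=L^kP_k+P_k'$, with $P_k$ of
order $\mathrm{ord}(P)-k$ and $P_k'$ smoothing. For
$\psi\in C^\infty_c(\R)$ put
$$U_\psi:=\int\psi(r)e^{-rL}dr,\qquad\mbox{so that}\quad U_\psi L=U_{\psi'} .$$
It follows that $U_\psi P$ is smoothing. Moreover, its trace norm
satisfies
\be\label{bound}
\|U_\psi P\|_1\le C\sum_{j\le k}\int e^{c|r|}|\psi^{(j)}(r)|\,dr,
\ee
with $C,c,k$ independent of $\psi$.

A {\em remainder} is a negligible operator of the form $S=1-[\db,G]$,
where $G$ is a pseudodifferential operator on $\cC$ that lowers the degree
by one. Remainders exist: the Kohn Laplacian $[\db,\db^*]$ is elliptic
near $\Sigma$, and we take for $G$ the product of $\db^*$ with a
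microlocal inverse of it. By cutting off the kernel of $G$, we can make
the kernel of $S$ supported as close to the diagonal as we wish. The
square of a remainder is a remainder.

\begin{lem}\label{lef}
The distribution $\ell(\psi):=\Str_\cC(U_\psi S)$ does not depend on the
remainder $S$. If $M$ is aperiodic, it vanishes on $(0,\infty)$.
\end{lem}
\begin{proof}
Let $S'=1-[\db,G']$ be another remainder. The operators $U_\psi$, $S$ and
$S'$ commute with $\db$, hence
$$U_\psi S-U_\psi SS'=[\db,U_\psi SG'],\qquad
U_\psi S'-U_\psi SS'=[\db,U_\psi GS'].$$
The right hand sides are brackets of $\db$ with smoothing operators, so
their supertraces vanish.

Suppose that $M$ is aperiodic and that $\psi$ has compact support in
$(0,\infty)$. By compactness, for $r$ in this support the flow at time
$-r$ moves every point by at least some $\delta>0$. If the kernel of $S$
is supported within $\delta/2$ of the diagonal, then the kernel of
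$U_\psi S$ vanishes on the diagonal.
\end{proof}

By (\ref{bound}), $\ell$ extends continuously to functions that decay at a
large enough exponential rate, together with their derivatives. Fix
$\psi\in C_c^\infty(0,\infty)$ of integral $1$, and let
$\Psi(r):=\int_{-\infty}^r\psi$.

\begin{lem}\label{res}
The function $F(\l):=-\ell(\Psi e^{-\l r})$, defined for large real $\l$,
extends meromorphically to $\C$, and $\Res_{\l_0}F=m(\l_0)$ for all
$\l_0$.
\end{lem}
\begin{proof}
Take a remainder $S=1-[\db,G]$ and set
$$\tilde S:=1-[a_\l,G]=S-\e[L,G],\qquad U_\l:=U_{\psi e^{-\l r}},\qquad
S_\l:=U_\l\tilde S^2 .$$
The operator $\tilde S^2=S^2-\e(S[L,G]+[L,G]S)$ is negligible. So $S_\l$
is an entire family of smoothing operators commuting with $a_\l$. As
$[a_\l,\iota]=L+\l$, we have $1-S_\l=[a_\l,Y_\l]$, for the entire family
$$Y_\l:=\iota\int_0^\infty(1-\Psi(r))e^{-r(L+\l)}dr+U_\l G(1+\tilde S).$$

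Consider the meromorphic function $\Str(\e h_\l S_\l)$; we omit the index
$\l$ in the computations. The principal parts of $h$ are smoothing, so the
supertrace of a residue has the usual cyclic property. Since $\e a=-a\e$,
$$\Str\Res\big(\e h[a,Y]\big)=\Str\Res\big(\e[a,h]Y\big)=\Str\Res(\e Y)=0 .$$
The residues of $\Str(\e h_\l S_\l)$ are therefore the numbers $m(\l_0)$.

Let now $\l$ be large and real. Then
$(L+\l)^{-1}=\int_0^\infty e^{-r(L+\l)}dr$ is bounded on the Sobolev
spaces of orders $-1,0,1$, and $h':=\iota(L+\l)^{-1}$ satisfies
$[a,h']=1$. The same cyclic argument gives
$$\Str(\e hS_\l)=\Str\big(\e hS_\l[a,h']\big)=\Str\big(\e[a,h]S_\l h'\big)
=\Str(\e S_\l h').$$
We have $\e\tilde S^2=\e S^2$, and $\e\iota$ is the projection on
$\eta\we\cC$. So the last expression equals
$$-\Str_\cC\big((L+\l)^{-1}U_\l S^2\big)
=-\Str_\cC\big(U_{\Psi e^{-\l r}}S^2\big)=F(\l).\qedhere$$
\end{proof}

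By Lemma \ref{lef}, the function $F$ does not depend on the metrics, and
it vanishes identically if $M$ is aperiodic. By Lemma \ref{res}, the same
is true of $m$.
\end{proof}

\section{The eta invariant and the integrality theorem}\label{eta}

\begin{thm}\label{integ}
Let $M$ be a closed aperiodic normal almost contact manifold, and let $W$
be a filling. Then all the numbers $\chi^p$ are integers. If $W$ is an
$SU$-filling, then $\chi^p(\sigma)$ is an integer for every $\sigma\in\R$.
\end{thm}

\begin{proof}
We fix $p$ and $\sigma$, with $\sigma=0$ unless $\det T$ is trivial, and
consider the basic bundle
$$E:=\Lambda^p(N\oplus\C)^*\otimes K^\sigma .$$
For $\sigma\neq0$, the bundle $K^\sigma$ is defined by a trivialization of
$\det T$. Then $E$ extends over $W$, with Chern character form
$\ch(\Lambda^pT^*)e^{-\sigma c_1(T)}$. After extending $\eta$ to $W$, the
bundle $E_\tau$ extends as well. Put
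$$I(\tau):=\re\int_W\Td(T)\ch(E_\tau),$$
using Bott connections near $M$. As in Proposition \ref{bott}, this does
not depend on the connections. It is a polynomial in $\tau$, and
$I(0)=\chi^p(\sigma)$.

We do not assume aperiodicity until the end of the proof. Call a
differential form on $M$ {\em natural} if it has one and the same
expression in all adapted coordinates, for all normal structures and all
metrics, with coefficients that are polynomials in $(\det g)^{-1}$ and in
the partial derivatives of $g_{j\bar k}$ and $\f$.

Suppose that $\tau$ is outside the countable set of Proposition
\ref{symm}, and let $A$ be the operator of $E_\tau$. For $u>0$ we set
$$e_u(A):=\frac12\sum_\mu n(\mu)\big(\sgn(\re\mu)-\erf(\sqrt u\,\mu)\big).$$
The terms have Gaussian decay in the strip that contains the spectrum.
Under $\mu\mapsto-\bar\mu$, the expression in parentheses is conjugated
and changes sign. Proposition \ref{symm} therefore implies:
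\be\label{esym}
\re e_u(A)\mbox{ does not depend on $g$, and vanishes if $M$ is aperiodic.}
\ee

\begin{lem}\label{local}
There is a real natural $(2n+1)$-form $\Phi_\tau$, polynomial in $\tau$,
such that the constant term in the expansion of $\re e_u(A)$ as $u\to0$ is
congruent modulo $\Z$ to
$$I(\tau)+\int_M\Phi_\tau .$$
The integral of $\Phi:=\Phi_{\tau=0}$ is unchanged if $M$ is replaced by
$\overline M$, or if $(\xi,\eta,g)$ is replaced by $(\xi/c,c\eta,c^2g)$
for a constant $c>0$.
\end{lem}
\begin{proof}
Let $D$ be the self-adjoint spin$^c$ Dirac operator of $M$, twisted by
$E_\tau$, defined by the Levi-Civita connection and the connections
$\nabla^u$. It has the same principal symbol as $A$. So $B:=A-D$ is a
bundle endomorphism; put $A_v:=D+vB$ for $0\le v\le1$. For $y\in\R$ let
$$f_y(\mu):=\tfrac12\big(\sgn(\re\mu-y)-\erf(\sqrt u\,\mu)\big).$$
As long as no eigenvalue of $A_v$ has real part $y$, the holomorphic
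functional calculus defines a trace class operator $f_y(A_v)$. Its trace
is the sum of $f_y$ over the eigenvalues, and
$$\frac{d}{dv}\Tr f_y(A_v)=\Tr\big(Bf_y'(A_v)\big)
=-\sqrt{u/\pi}\,\Tr\big(Be^{-uA_v^2}\big).$$
Changing $y$ changes the trace by an integer independent of $u$. Hence,
for a small $y<0$ and some $k\in\Z$,
$$e_u(A)=\Tr f_y(D)-\sqrt{u/\pi}\int_0^1\Tr\big(Be^{-uA_v^2}\big)dv+k .$$
The operators $A_v^2$ are of Laplace type. The coefficient of $u^{-1/2}$
in the last trace is thus the integral of a heat coefficient \cite{gil},
and this is a natural form. Here we use that $K^\sigma$ is locally the
trivial basic bundle with metric $(\det g)^{-\sigma}$.

The constant term of $\Tr f_y(D)$ is the reduced eta invariant
$\frac12(\eta_D(0)+\dim\ker D)$. By the theorem of Atiyah, Patodi and
Singer \cite{aps}, it is congruent modulo $\Z$ to
$$\int_W\hat A(TW)\,e^{c_1(T)/2}\ch(E_\tau),$$
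computed with a product metric and the connections $\nabla^u$ near $M$. We
now make two changes of connection. First we replace the Levi-Civita
connection by $\nabla^u$, which turns $\hat A(TW)e^{c_1(T)/2}$ into
$\Td(T)$. Then we replace the connections $\nabla^u$ by the Bott
connections determined by $g$. Each change adds the integral over $M$ of a
natural transgression form. We define $\Phi_\tau$ as the real part of the
sum of these two forms and of the heat term.

Let $\tau=0$. Passing to $\overline M$ conjugates $D$, $B$ and all the
connections, and so it conjugates each of the three integrals. The
rescaling leaves the connections unchanged, and divides $D$ and $B$ by
$c$, up to a unitary equivalence. This does not affect the constant term.
\end{proof}

By (\ref{esym}) and Lemma \ref{local}, $\int_M\Phi_\tau$ is independent of
$g$ modulo $\Z$. Since the space of metrics is connected, it is
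independent of $g$. Letting $\tau\to0$, we see that the same holds for
$\int_M\Phi$. The main point is that this invariant is zero.

\begin{lem}\label{gf}
$\int_M\Phi=0$.
\end{lem}
\begin{proof}
{\em Step 1. Reduction to weight zero.}
Give weight $1$ to $dt$ and to $\f$, and weight $-1$ to each derivative
$\d_t$. Replacing $(\xi,\eta)$ by $(\xi/c,c\eta)$, with $g$ fixed,
multiplies a term of weight $k$ by $c^k$. So the components $\Phi^{(k)}$
of $\Phi$ of the various weights are natural. By Lemma \ref{local}, this
replacement has the same effect on $\int_M\Phi$ as a rescaling of $g$,
hence it has none. Therefore $\int_M\Phi=\int_M\Phi^{(0)}$ for every $g$,
and this number does not depend on $g$.

We apply this to the product $Y\x S^1$ of a complex torus and a circle,
with the normal structure defined by an arbitrary function $\f$ on $Y$. It
has the $SU$-filling $\{|\zeta|\le e^{-\f}\}\subset Y\x\C$. Every finite
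jet of $(g,\f)$ occurs on such a manifold. It follows that the
Euler--Lagrange expression of $\Phi^{(0)}$ with respect to $g$ vanishes
identically.

\smallskip
{\em Step 2. A closed form on the space of jets.}
Let $\cJ\to M$ be the bundle of infinite jets of metrics. We use its
variational bicomplex $(\Omega^{r,q},d_H,d_V)$, restricted to natural
forms, see \cite{and}. An element of $\Omega^{r,q}$ is thus a natural
differential operator, linear and skew-symmetric in $q$ variations of $g$,
with values in $r$-forms on $M$. The function $\f$ is not varied.

If $q\ge1$ and $r\le2n$, every $d_H$-closed element of $\Omega^{r,q}$ is
$d_H$-exact. Indeed, its principal symbol is a polynomial in $q$ covectors
$\zeta_1,\dots,\zeta_q$, with values in $r$-forms. On symbols, $d_H$ is
the exterior product with $\zeta_1+\dots+\zeta_q$. This Koszul complex is
exact below the top degree, and it has a contracting homotopy equivariant
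under the linear group. The symbol has therefore a natural primitive. We
turn this primitive into a natural operator by means of the Levi-Civita
connection and $\nabla^u$. Subtracting $d_H$ of this operator lowers the
order, and we conclude by induction.

By Step 1 and a covariant integration by parts, there is
$\Phi_1\in\Omega^{2n,1}$ with $d_V\Phi^{(0)}+d_H\Phi_1=0$. By the
exactness just proved, we find successively $\Phi_q\in\Omega^{2n+1-q,q}$
with $d_V\Phi_{q-1}+d_H\Phi_q=0$, and at the last step
$d_V\Phi_{2n+1}=0$. Both differentials preserve the weight, so we can take
all the $\Phi_q$ of weight zero. Then
$$\tilde\Phi:=\Phi^{(0)}+\Phi_1+\dots+\Phi_{2n+1}$$
is a closed form on $\cJ$. Its pull-back by the jet of $g$ is
$\Phi^{(0)}$. The fibers of $\cJ$ are convex, hence
$\int_M\Phi=\int_Mj^*\tilde\Phi$ for {\em every} smooth section $j$ of
$\cJ$, holonomic or not.

\smallskip
{\em Step 3. Restriction to flat jets.}
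Let $\cJ_0\subset\cJ$ consist of the jets of the metrics
$\sum|dz_k|^2$, where $z$ runs over all adapted coordinate systems. A
fiber of $\cJ_0$ is the space of formal holomorphic coordinate systems
modulo $U(n)$. It is contractible, so we can choose $j$ with values in
$\cJ_0$.

On $\cJ_0$ all the $t$-derivatives of $g$ vanish, together with their
differentials, so no variable of negative weight is left. Since
$\tilde\Phi$ has weight zero, its restriction involves neither $dt$ nor
$\f$. It is therefore the pull-back of a closed form on the bundle of
formal holomorphic coordinates of $\C^n$ modulo $U(n)$, invariant under
local biholomorphisms. In other words, it is a Gelfand--Fuks cocycle of
degree $2n+1$, relative to $U(n)$, of the real Lie algebra of formal
holomorphic vector fields.

By the theorem of Gelfand and Fuks, in the form given by Bott and
Haefliger \cite{bh}, this relative cohomology is computed by the algebra
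$$WU_n=\Lambda(u_1,\dots,u_n)\otimes\mathcal S/\mathcal I\otimes
\overline{\mathcal S/\mathcal I},\qquad du_k=c_k-\bar c_k .$$
Here $\mathcal S=\C[c_1,\dots,c_n]$ is graded by giving $c_k$ the grade
$k$, and $\mathcal I$ is the ideal of elements of grade $>n$. The generators $c_k$, $\bar c_k$
and $u_k$ correspond to the Chern forms of a Bott connection on $N$, to
their conjugates, and to the transgressions between them; see also
\cite{asuke}.

Now $WU_n$ is the Koszul complex computing
$\mathrm{Tor}^{\mathcal S}(\mathcal S/\mathcal I,\mathcal S/\mathcal I)$.
The part of $\mathrm{Tor}_k$ of grade $w$ has cohomological degree $2w-k$,
and for $k\ge1$ it vanishes unless $w\ge n+k$. So $H^{2n+1}(WU_n)$ is the
part of grade $n+1$ of $\mathrm{Tor}_1=\mathcal I/\mathcal I^2$. It is
spanned by the transgressions of the polynomials of grade $n+1$. By the
proof of Proposition \ref{bott}, there is thus a real polynomial $P$,
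depending only on $n$, $p$ and $\sigma$, such that
$$\int_M\Phi=\im\cB(P).$$
The same identity holds for $\overline M$. There the left hand side is the
same, by Lemma \ref{local}, and the right hand side has the opposite sign,
by Proposition \ref{bott}. Both sides therefore vanish.
\end{proof}

Suppose finally that $M$ is aperiodic. By (\ref{esym}) and Lemma
\ref{local}, the polynomial $I(\tau)+\int_M\Phi_\tau$ takes integer values
outside a countable set, hence also at $\tau=0$. By Lemma \ref{gf}, its
value there is $\chi^p(\sigma)$.
\end{proof}

\section{Closed orbits on spheres}\label{spheres}

We first extract from Theorem \ref{integ} a condition that depends only on
the homotopy class of the almost contact structure.

\begin{prop}\label{cong}
Let $M$ be a closed aperiodic normal almost contact manifold of dimension
$2d-1$, with a filling $W$.
\begin{enumerate}
\item If $d$ is odd, then $\cB(c_d)$ is even.
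\item If $d$ is even and $W$ is an $SU$-filling, then
$d\cdot\cB(c_d)\equiv0\pmod{24}$.
\end{enumerate}
\end{prop}
\begin{proof}
In terms of the Chern roots $x_1,\dots,x_d$ of $T$ and a variable $y$, we
have the formal identity
\be\label{gen}
\sum_p(-1)^pe^{(p-d/2)y}\ch(\Lambda^pT^*)\Td(T)
=\prod_{k=1}^d\Big(x_k\cosh\frac y2-v_k\sinh\frac y2\Big),
\ee
where $v_k:=x_k\coth(x_k/2)=2+x_k^2/6+\cdots$ is even in $x_k$. The part
of degree $d$ in the $x_k$ is even in $y$, so
\be\label{dual}
(-1)^p\chi^p=(-1)^{d-p}\chi^{d-p}.
\ee
Setting $y=0$ gives $\sum_p(-1)^p\chi^p=\cB(c_d)$. If $d$ is odd, this sum
is even by (\ref{dual}) and Theorem \ref{integ}.

Let $d$ be even. The coefficient of $y$ in (\ref{gen}) is $-c_{d-1}$, plus
terms of degree greater than $d$. Multiplying by $e^{-\sigma c_1}$, we get
$$\sum_p(-1)^p\Big(p-\frac d2\Big)\chi^p(\sigma)=\sigma\re\cB(c_1c_{d-1}).$$
The left hand side is an integer for all real $\sigma$, hence
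$\re\cB(c_1c_{d-1})=0$. The coefficient of $y^2$ in (\ref{gen}) has, in
degree $d$, the component
$$\frac d8c_d+\frac1{12}\sum_{k\ne l}x_k^2\prod_{r\ne k,l}x_r
=\frac d{24}c_d+\frac1{12}c_1c_{d-1};$$
this is the identity of \cite{lw}. Together with (\ref{dual}), it gives
$$\frac d{24}\cB(c_d)=\frac12\sum_p(-1)^p\Big(p-\frac d2\Big)^2\chi^p
=\sum_{p<d/2}(-1)^p\Big(p-\frac d2\Big)^2\chi^p\in\Z .\qedhere$$
\end{proof}

\begin{thm}\label{seifert}
The Reeb field of a normal almost contact structure on a closed manifold
$M$ of dimension $m$ has a closed orbit in each of the following cases:
\begin{enumerate}
\item $M$ is an integral homology sphere, and $m\not\equiv7\pmod8$;
\item $M=S^m$, the structure is homotopic to the standard one through
almost contact structures, and $m\not\equiv47\pmod{48}$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $m=2d-1\ge3$, and suppose that $M$ is aperiodic. If $W$ is a filling
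of a homology sphere, Poincar\'e duality with coefficients in any field
shows that the intersection form on $H^d(W)$ is non-degenerate, and that
$\chi(W)\equiv1+b_d(W)\pmod 2$.

If $d$ is odd, the real intersection form is skew-symmetric. So $b_d$ is
even and $\chi(W)$ is odd. This contradicts Propositions \ref{bott} and
\ref{cong}.

Let $d\equiv2\pmod4$. As $H^2(M,\Z)=0$, the stable complex structure of
$M$ reduces to $SU$. The $SU$-bordism groups vanish in dimensions $8k+3$
\cite{cf}, so $M$ has an $SU$-filling $W$. This manifold is spin, hence
its Wu classes vanish in degrees not divisible by $4$. The intersection
form on $H^d(W,\Z_2)$ is then alternating, and again $\chi(W)$ is odd. So
$\cB(c_d)$ is odd, and $d\cdot\cB(c_d)$ is not divisible by $4$. This
contradicts Proposition \ref{cong}, and proves the first case.

In the second case we may assume that $d$ is even. The almost complex
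structure of $X$ extends over the ball, which is thus an $SU$-filling with
$\cB(c_d)=1$. By Proposition \ref{cong}, $24$ divides $d$, that is,
$m\equiv47\pmod{48}$.
\end{proof}

\begin{cor}
Let $M_1$ and $M_2$ be normal almost contact manifolds, each of which is a
circle or satisfies one of the hypotheses of Theorem \ref{seifert}. Then
$M_1\x M_2$, with the complex structure of Morimoto, contains an elliptic
curve.
\end{cor}
\begin{proof}
As $J\xi_1=\xi_2$, a product of two closed orbits is a complex torus.
\end{proof}

Proposition \ref{cong} applies to many other manifolds. For instance, let
$M$ be the link of an isolated hypersurface singularity of even complex
dimension $d$, with Milnor number $\mu$. The Milnor fiber is an
$SU$-filling with Euler characteristic $1+\mu$. So every normal structure
in the homotopy class of the natural almost contact structure has a closed
orbit, unless $24$ divides $d(1+\mu)$.

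The following example shows that Theorem \ref{seifert} covers flows that
are far from isometric. The surgery in it is similar to those used by
Tsuji \cite{tsuji} on $S^3\x S^3$.

\smallskip
{\noindent\bf Example.} McMullen \cite{mcm} constructed an automorphism
$f$ of a K3 surface $Y$ with the following properties. It has positive
entropy; its characteristic polynomial on $H^2(Y,\Z)$ takes the value
$\pm1$ at $1$; and it has a fixed point near which, in suitable
coordinates,
$$f(z_1,z_2)=(e^{2\pi i\alpha_1}z_1,e^{2\pi i\alpha_2}z_2),\qquad
0<\alpha_1,\alpha_2<1 .$$
The suspension $M_0$ of $f$ is a normal almost contact manifold, with
$\eta=dt$. It has the homology of $S^1\x S^4$, and $\pi_1(M_0)=\Z$ is
generated by the orbit $\gamma$ through the fixed point.

Put $w:=t-is$. Near $\gamma\x\R$, the complex manifold $M_0\x\R$ has the
coordinates $\zeta:=e^{2\pi iw}\in\C^*$ and
$x_k:=e^{2\pi i\alpha_kw}z_k$. Set $y_k:=x_k/\zeta$. For a small
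$\delta>0$, a punctured neighborhood of $\gamma\x\R$ is then the part
$\zeta\neq0$ of
$$\mathcal U:=\Big\{(\zeta,y)\in\C\x(\C^2\sm0)\ \Big|\
\rho:=\sum_k|y_k|^2|\zeta|^{2-2\alpha_k}<\delta\Big\}.$$
We remove $\gamma\x\R$ and glue in $\mathcal U$. The commuting flows of
$\d_s$ and $\xi$ extend holomorphically, with weights
$(1,\alpha_1-1,\alpha_2-1)$, and they preserve $\rho$. The equation
$\sum_k|y_k|^2e^{4\pi(1-\alpha_k)s_1}=1$ defines a function $s_1$ on
$\mathcal U$ with $\d_ss_1=1$ and $\xi s_1=0$. Interpolating between $s_1$
and $s$ by a cut-off function of $\rho$, we get a global function with the
same two properties. Its zero set $M$ is a closed normal almost contact
manifold.

The manifold $M$ is obtained from $M_0$ by replacing a tube $S^1\x D^4$
around $\gamma$ with $D^2\x S^3$. It is thus a simply connected homology
$5$-sphere, hence diffeomorphic to $S^5$. Outside the tube, which is
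invariant and carries no entropy, the flow has not changed. So $S^5$ has a
normal almost contact structure whose flow has positive entropy. In
particular, this flow preserves no Riemannian metric.

\begin{rem}\label{open}
In dimensions $2d-1=8k+7$, Proposition \ref{cong} gives a closed orbit
exactly for the homotopy classes with $d\cdot\cB(c_d)\not\equiv0\pmod{24}$.
On $S^7$, these are the classes for which $\cB(c_4)$ is not divisible by
$6$. We do not know whether the remaining classes contain aperiodic normal
structures. Nor does the method apply to an arbitrary transversely
holomorphic flow, since the form $\eta$ is needed to define the family
$a_\l$.
\end{rem}

\end{document}
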